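\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\id}{id}
\newcommand{\DHR}{\mathsf{DHR}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\DW}{\mathrm{DW}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sX}{\mathsf X}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
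\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{fact}[equation]{Fact}

\title{Classification of rational 2D abstract spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The article [arXiv:2609.20725] computed the superselection category of the 2D braided quantum spin systems, which are the boundary algebras of (3+1)D Walker--Wang models.
In this article, we study all 2D abstract spin systems which share two properties with these examples: Haag duality for disks, and a commuting square condition for adding one site to a disk.
We show that their charges always form the representation category of a finite supergroup.
When the charges are bosons, we give a classification: the spin system is stably isomorphic to the tensor product of an invertible spin system with the Dijkgraaf--Witten net of a finite group $G$ and a class $\omega\in H^4(G,U(1))$, and both factors are unique.
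This proves the Lan--Kong--Wen classification of (3+1)D topological orders with bosonic particles at the level of boundary algebras.
As an application, we factor the braided spin system of any unitary braided fusion category with Tannakian M\"uger center.
\end{abstract}

\maketitle

\section{Introduction}

In algebraic quantum field theory, a net of local observables determines its own charges.
In high enough dimension, the charges are the representations of a compact group, and the observables are the invariant part of a net of charged fields \cite{DR89,DR90}.
There are two lattice versions of this theory.
One starts from von Neumann algebras indexed by a poset of cones and produces a braided category of superselection sectors \cite{BBC,FLPS}.
The other starts from an \emph{abstract spin system}, a net of finite dimensional algebras which need not be a tensor product over sites, and produces a braided category of \emph{DHR bimodules} \cite{Jon24}.

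Abstract spin systems arise as boundary algebras of topologically ordered models in one dimension higher \cite{JNPW}.
Topological holography predicts that the boundary algebra and the bulk order determine each other.
For Levin--Wen models this is a theorem of Bunner and Jones \cite{BJ}, where boundary algebras are compared by \emph{stable isomorphism}: bounded spread isomorphism after adding an infinite dimensional ancilla to each site.
For (3+1)D models, the basic boundary algebras are the braided quantum spin systems of \cite{JNP}, and \cite{FLPS} recovered the input braided category from the sectors of a distinguished state.
The DHR category needs no state, but as observed in \cite{JNP}, it sees the particles of the bulk and misses the loops.

There is a precise prediction for what is missing.
Lan, Kong, and Wen argued that, modulo invertible phases, every (3+1)D topological order whose particles are bosons is a Dijkgraaf--Witten theory for a finite group $G$ and a class $\omega\in H^4(G,U(1))$ \cite{LKW}.
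Johnson-Freyd gave a mathematical treatment in which a topological order is defined to be a higher category \cite{JF}.
Both arguments assume that the excitations form a finite and nondegenerate higher category.

In this article, we derive the classification from the local algebras.
We work on the triangular lattice, and call an abstract spin system $A$ \emph{rational} if it has a faithful trace and satisfies two axioms (see Definition~\ref{def:rational}):
\begin{itemize}
\item (Haag duality) $A(D^c)'=A(D)$ whenever $D$ is a disk or empty, and
\item (fusion) when a site $x$ is attached to a disk $D$ along an arc $S$, multiplication identifies the Connes fusion $L^2A(S\cup x)\boxtimes_{A(S)}L^2A(D)$ with $L^2A(D\cup x)$.
\end{itemize}
We do not assume translation invariance, a bound on the local dimensions, or anything about excitations.
We call $A$ \emph{complete} if moreover Haag duality holds for every finite set.
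Following \cite{Haah,JST}, a net is \emph{invertible} if it is a tensor factor of an ordinary spin system with infinite dimensional sites.

\begin{thmalpha}\label{thm:A}
Let $A$ be a rational spin system.
Then $\DHR(A)\cong\Rep(G,z)$ for a finite group $G$ and a central element $z$ with $z^2=1$.
If $z=1$, then $A$ is the fixed point net of an action of $G$ on a complete spin system $F$.
Every complete spin system is invertible.
\end{thmalpha}

When $z=1$, we call $A$ \emph{bosonic}, $G$ its \emph{gauge group}, and $F$ its \emph{field net}.
For each $\omega\in H^4(G,U(1))$, there is a spin system on which $G$ acts with anomaly $\omega$.
We call its invariant part the \emph{Dijkgraaf--Witten net} $\DW(G,\omega)$; see \S\ref{sec:DW}.
Our main result says that, apart from an invertible factor, these are the only examples.

\begin{thmalpha}\label{thm:B}
Let $A$ be a bosonic rational spin system with gauge group $G$ and field net $F$.
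There is a class $\omega(A)\in H^4(G,U(1))$ such that
\[
A\quad\text{is stably isomorphic to}\quad F\otimes\DW(G,\omega(A)).
\]
Two bosonic rational spin systems are stably isomorphic if and only if their field nets are stably isomorphic and some isomorphism of their gauge groups matches their classes.
Every finite group, every class, and every stable isomorphism class of complete spin systems occur together in this way.
\end{thmalpha}

Modulo invertible nets, the information which the DHR category misses is therefore exactly $\omega$.
For the examples of \cite{JNP,FLPS}, we obtain the following.

\begin{coralpha}\label{cor:C}
Let $\cB$ be a unitary braided fusion category with M\"uger center $\Rep(G)$.
The braided spin system of $\cB$ is stably isomorphic to $F\otimes\DW(G,\omega_\cB)$ for a complete spin system $F$ and a class $\omega_\cB\in H^4(G,U(1))$, which is unique up to automorphisms of $G$.
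If $\cB$ is modular, the braided spin system is invertible.
\end{coralpha}

The main tool is a local conditional expectation which \emph{erases} one site using operators from the complementary region.
Haag duality produces these maps.
They transport charges, they embed a complete spin system into an ordinary one, and they allow us to apply different group elements on different parts of the plane.

Several ingredients come from earlier work.
The braiding of DHR bimodules is due to Jones \cite{Jon24}.
The field net is that of Doplicher and Roberts, and its completeness is an analogue of the index computations of \cite{KLM}.
The way we cut a 1D algebra goes back to \cite{GNVW,FH}.
Degree four anomalies of group actions on 2D spin systems were defined in \cite{EN,KX,KS}; we construct ours directly, as we need invariance under all stable isomorphisms.
Disentangling a symmetry with auxiliary $G$-spins is the method of \cite{SS} in 1D, where actions were also classified in \cite{BDDC}.
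Our \emph{frames} are essentially the background gaugings of \cite{SZJL}, who found an obstruction to their existence when ancillas are finite dimensional.

The results have three limits.
We classify boundary algebras, and make no claim about circuits between bulk ground states.
When $z\neq1$, we only determine the DHR category.
Finally, we do not classify the invertible factor.
By \cite{JST}, that is a question about 3D invertible phases, which \cite{LKW} also sets aside.

\subsection*{AI use statement}
This article was written by a language model.

\section{Background}

\subsection{Geometry of the lattice}

Let $\Lambda$ be the triangular lattice with its graph metric, with one lattice direction horizontal.
We write $X^{+r}$ for the $r$-neighborhood of $X$, $x^+:=\{x\}^{+1}$, and $\partial x:=x^+\setminus x$, which is a 6-cycle.
A \emph{clique} is a nonempty set of mutually adjacent sites.
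An \emph{arc} is a nonempty proper connected subset of some $\partial x$.
A \emph{disk} is a finite nonempty connected set with connected complement; cliques, arcs, and balls are disks.
A site $x\notin D$ \emph{attaches} to a disk $D$ \emph{along} $S=D\cap\partial x$ if $S$ is an arc, in which case $D\cup x$ is a disk.
We use two elementary facts.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G:spiral} Every ball is obtained from its center by attaching sites one at a time, in a spiral which passes through the smaller concentric balls.
\item\label{G:clique} For every $S\subseteq\partial x$, the set $S\cup x$ is a disk. If a clique $T$ meets $S$ and $T\cap x^+\subseteq S$, then $S\cup x\cup T$ is obtained from $S\cup x$ by attaching at most two sites, which lie outside $x^+$.
\end{enumerate}

\subsection{Nets and rational spin systems}

A \emph{net} $\fA$ is a $*$-algebra which is the union of von Neumann algebras $\fA(X)$, indexed by finite $X\subset\Lambda$, with normal unital inclusions for $X\subseteq Y$, such that disjoint sets give commuting algebras.
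For infinite $Z$, $\fA(Z)$ is the union of the $\fA(X)$ with $X\subset Z$.
Commutants are taken inside $\fA$, products of subspaces mean linear spans, and tensor products of nets are formed locally using the spatial tensor product.

A unital $*$-homomorphism $\fA\to\fB$ has \emph{spread} at most $r$ if it maps each $\fA(X)$ normally into $\fB(X^{+r})$.
All homomorphisms of nets have bounded spread, as do the inverses of isomorphisms.
Let $\cK$ be the net with $\cK(X)=\bigotimes_{x\in X}\cK_x$ and $\cK_x=B(\ell^2)$, and set $\fA^\st:=\fA\otimes\cK$.
We say $\fA$ and $\fB$ are \emph{stably isomorphic} if $\fA^\st\cong\fB^\st$, and $\fA$ is \emph{invertible} if $\fA\otimes\fA'\cong\cK$ for some net $\fA'$.
Note that $\cK\otimes\cK\cong\cK$.

\begin{definition}\label{def:rational}
An \emph{abstract spin system} is a net $A$ of finite dimensional algebras with $A(\emptyset)=\bbC$, such that $A(X)$ is generated by the $A(T)$ for cliques $T\subseteq X$.
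It is \emph{rational} if it has a faithful tracial state $\tau$, with trace preserving conditional expectations $E_X\colon A\to A(X)$, such that:
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} $A(D^c)'=A(D)$ whenever $D$ is a disk or empty.
\item\label{R2} If $x$ attaches to a disk $D$ along $S$, then $E_D(A(S\cup x))=A(S)$ and $A(D\cup x)=A(S\cup x)A(D)$.
\end{enumerate}
A rational spin system is \emph{complete} if $A(X^c)'=A(X)$ for all finite $X$.
\end{definition}

Axiom \ref{R2} asks for a nondegenerate commuting square, which is equivalent to the fusion axiom in the introduction.

A \emph{basis} for a conditional expectation $E\colon P\to Q$ is a finite set $\{b_i\}\subset P$ with $a=\sum_ib_iE(b_i^*a)$ for all $a\in P$, or equivalently $a=\sum_iE(ab_i)b_i^*$ \cite{Wat}.

\begin{fact}\label{fact:full}
A faithful conditional expectation $E\colon P\to Q$ of finite dimensional $\rm C^*$-algebras has a basis.
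The matrix $\Pi=(E(b_i^*b_j))$ is a projection in $M_n(Q)$, and it is full because $1=\sum E(b_i)\Pi_{ij}E(b_j^*)$.
For any full projection $\Pi\in M_n(Q)$, comparison of projections gives a column $w$ with entries in $Q\otimes B(\ell^2)$ such that $w^*w=1$ and $ww^*=\Pi\otimes1$.
\end{fact}

\begin{lemma}\label{lem:squares}
Let $A$ be rational.
\begin{enumerate}
\item If $x\notin X$ and $S=X\cap\partial x$, then $A(X\cup x)=A(S\cup x)A(X)=A(X)A(S\cup x)$.
\item Let $S\subseteq\partial x$, and let $D$ be obtained from $S\cup x$ by attaching sites outside $x^+$. Then $E_{D\setminus x}=E_S$ on $A(S\cup x)$. Hence a basis for $E_S\colon A(S\cup x)\to A(S)$ is also a basis for $E_{D\setminus x}\colon A(D)\to A(D\setminus x)$.
\item If $B$ is a ball of radius at least $2$ and $y\notin B^{+1}$, then $\tau(ab)=\tau(a)\tau(b)$ for $a\in A(B)$ and $b\in A(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
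(1) Let $T\subseteq X$ be a clique.
If $T$ misses $S$, then $A(T)$ commutes with $A(S\cup x)$.
Otherwise, \ref{G:clique} and \ref{R2} give $A(S\cup x)A(T)\subseteq A(S\cup x\cup T)\subseteq A(X)A(S\cup x)$.
So $A(X)A(S\cup x)$ is stable under right multiplication by generators of $A(X\cup x)$, and hence equals it.
Taking adjoints gives the other order.

(2) It suffices to show that if $a\in A(S\cup x)$ is orthogonal to $A(D\setminus x)$, and $y\notin x^+$ attaches to $D$ along $I$, then $a$ is orthogonal to $A((D\cup y)\setminus x)$.
By (1), this algebra is spanned by products $st$ with $s\in A(D\setminus x)$ and $t\in A(I\cup y)$.
By \ref{R2}, $E_D(t)\in A(I)\subseteq A(D\setminus x)$, so $\tau(a^*st)=\tau(a^*sE_D(t))=0$.
The claim about bases now follows from (1).

(3) Let $y_1$ be adjacent to $B$, and take a shortest path $y_1,\dots,y_n=y$ whose later sites lie outside $B^{+1}$.
These sites attach in turn, with $y_j$ attaching along $y_{j-1}$ for $j>1$.
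By \ref{R2}, $E_B(b)\in A(B\cap\partial y_1)$.
Using two choices of $y_1$ on opposite sides of $B$, we see that $E_B(b)$ commutes with every clique algebra, so it is a scalar.
\end{proof}

\subsection{Example: 2D braided quantum spin systems}\label{sec:braided}

Let $\cB$ be a unitary braided fusion category and let $\sX$ be the sum of its simple objects.
Place a strand labeled by $\sX$ at each site.
As in \cite{JNP,FLPS}, a topological disk in the plane has an algebra of endomorphisms of the strands it contains, and the braiding makes these algebras include into each other.
We identify the square lattice used there with $\Lambda$ by adding a diagonal to each square.
Let $A_\cB(X)$ be generated by the algebras of the cliques in $X$.

\begin{proposition}\label{prop:braided}
$A_\cB$ is rational, and $A_\cB(D)=\End(\sX^{\otimes D})$ for each disk $D$.
\end{proposition}

\begin{proof}
Suppose $V$ contains every simple object.
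Then every morphism $V\otimes W\otimes\overline W\to\overline U\otimes U\otimes V$ is a sum of morphisms factoring through $V$.
By Frobenius reciprocity, $\End(U\otimes V\otimes W)=\End(U\otimes V)\End(V\otimes W)$.
These algebras form a commuting square over $\End(V)$ for the normalized categorical trace.
Adding one leaf at a time, the algebra of a neighborhood of a tree in $\Lambda$ is generated by the algebras of its edges.
This gives the second claim.
If $x$ attaches to $D$ along $S$, we may order the strands so that $U$, $V$, $W$ consist of those in $D\setminus S$, $S$, $x$.
This gives \ref{R2}.

For \ref{R1}, let $f$ commute with $A_\cB(D^c)$ and lie in the algebra of a large ball $B\supset D$.
Choose a spanning tree of $B\setminus D$, with one extra leaf outside $B$.
We may then order the strands as $U\otimes V\otimes\sX$ with $U=\sX^{\otimes D}$, so that $f\in\End(U\otimes V)$ and $f\otimes\id_\sX$ commutes with $\id_U\otimes\End(V\otimes\sX)$.
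Fix isometries $i\colon1\to\sX$ and $\iota\colon1\to V$, and put $f_0:=(\id\otimes\iota^*)f(\id\otimes\iota)$.
For a simple object $c$ and isometries $s\colon c\to V$ and $t\colon c\to\sX$, commutation with $(s\otimes i)(\iota\otimes t)^*$ gives $f(\id\otimes s)=(\id\otimes s)(f_0\otimes\id_c)$.
Hence $f=f_0\otimes\id_V$.
\end{proof}

\subsection{Example: Dijkgraaf--Witten nets}\label{sec:DW}

Let $G$ be a finite group, and place a spin $\ell^2(G)$ on each element of the set $\cV$ of triangles of $\Lambda$.
Define $\cG(X):=\bigotimes_{\Delta\in\cV}\cG_\Delta(X)$, where $\cG_\Delta(X)$ is the full matrix algebra if $\Delta\subseteq X$, the diagonal algebra if $\Delta$ meets both $X$ and $X^c$, and $\bbC$ otherwise.
Checking the axioms one triangle at a time shows that $\cG$ is complete.
It is isomorphic to an ordinary spin system with two spins per site, so $\cG^\st\cong\cK$.

We write $g\in G^\cV$ for a spin configuration, $\mathbf 1$ for the constant identity configuration, and $L_h$ for the automorphism of $\cG$ which multiplies every spin on the left by $h\in G$.
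Let $\cP$ be the group of automorphisms of $\cG$ fixing all diagonal operators.
Such an automorphism multiplies each transition $|g'\rangle\langle g|$, where $g'$ and $g$ differ in finitely many spins, by a phase $c(g',g)$.
The phases which occur are exactly those for which $c(g'',g')c(g',g)=c(g'',g)$, and for which the phase of a one-spin change depends only on the spins within a fixed distance.

The group $\cP$ is abelian, and $G$ acts on it by conjugation with $L$.
The formula $h\mapsto d_hL_h$ defines an action $dL$ of $G$ exactly when $d\in Z^1(G,\cP)$, and cohomologous cocycles give actions conjugate under $\cP$.
All of this also makes sense with two spins on each triangle, that is, for $\cV\sqcup\cV$.
We prove the following in Appendix~\ref{app:phases}.

\begin{proposition}\label{prop:phases}
There is an isomorphism $H^1(G,\cP)\to H^4(G,U(1))$, written $d\mapsto[d]$, with the following properties.
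\begin{enumerate}
\item If a map $p$ between sets of spins has bounded displacement, and $(p_*d)_h(g',g):=d_h(g'\circ p,g\circ p)$, then $[p_*d]=[d]$.
\item If $d$ and $d'$ agree on all transitions which only change spins in some upper or lower half-plane, then $[d]=[d']$.
\item Every class has a representative for which each $d_h$ comes from a product over $x\in\Lambda$ of phases depending only on the six spins around $x$.
\end{enumerate}
\end{proposition}

If $G$ acts on an abstract spin system $F$ preserving each $F(X)$, the \emph{fixed point net} assigns to $X$ the algebra generated by the $F(T)^G$ for cliques $T\subseteq X$.
For a representative $d$ of $\omega$ as in (3), the action $dL$ preserves each $\cG(X)$, and we define $\DW(G,\omega)$ to be its fixed point net.
Actions of this form are the boundary symmetries of the group cohomology models of \cite{CGLW}.
We will see in Proposition~\ref{prop:converse} that $\DW(G,\omega)$ is rational.

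\section{The Field Net}

Throughout this section, $A$ is a rational spin system.

\subsection{Erasing a site}

\begin{definition}
For $S\subseteq\partial x$, the pair $(x,S)$ is \emph{erasable} if there are finitely many $k_m\in A(x^+\setminus S)$ such that $\Phi(a):=\sum_mk_mak_m^*$ restricts to a faithful conditional expectation $A(S\cup x)\to A(S)$.
\end{definition}

In this case, choose a basis $b_i\in A(S\cup x)$ for $\Phi$.
Let $Z\ni x$ be any set with $Z\cap\partial x=S$.
The $k_m$ commute with $A(Z\setminus x)$, so by Lemma~\ref{lem:squares}(1), $\Phi$ is a faithful conditional expectation $A(Z)\to A(Z\setminus x)$ with the same basis.
We call this \emph{erasing $x$ from $Z$}.

\begin{lemma}\label{lem:erase}
If $S\subseteq\partial x$ and $A(S^c)'=A(S)$, then $(x,S)$ is erasable.
In particular, this holds when $S$ is an arc or empty, and for all $S$ when $A$ is complete.
\end{lemma}

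\begin{proof}
Put $S':=\partial x\setminus S$, let $\{k_m\}$ be a basis for $E_{S'}\colon A(S'\cup x)\to A(S')$, and set $\Phi_0(a):=\sum k_mak_m^*$ for $a\in A(S\cup x)$.
We claim that $\Phi_0(a)$ commutes with $A(T)$ for each clique $T\subseteq S^c$.
This is clear if $T$ misses $x^+$.
Otherwise, put $D:=S'\cup x\cup T$.
By \ref{G:clique} and Lemma~\ref{lem:squares}(2), $\{k_m\}$ is a basis for $E:=E_{D\setminus x}$ on $A(D)$.
Since $a$ commutes with $A(D\setminus x)$, for $b\in A(D)$ we have
\[
b\,\Phi_0(a)=\sum_{m,n}k_nE(k_n^*bk_m)\,a\,k_m^*=\sum_{m,n}k_n\,a\,E(k_n^*bk_m)k_m^*=\Phi_0(a)\,b.
\]
Hence $\Phi_0(a)\in A(S)$.

If $\Phi_0(aa^*)=0$, then $k_ma=0$ for all $m$, and if $\Phi_0(a^*a)=0$, then $ak_m^*=0$ for all $m$.
In the latter case, $1=\sum E_{S'}(k_m)k_m^*$ gives $a=\sum E_{S'}(k_m)ak_m^*=0$, so $\Phi_0$ is faithful.
Likewise, $1=\sum k_mE_{S'}(k_m^*)$ shows that $\zeta:=\Phi_0(1)$ is invertible.
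As $\zeta$ lies in both $A(S)$ and $A(S'\cup x)$, the operators $\zeta^{-1/2}k_m$ have the required properties.
\end{proof}

Erasure lets us improve the localization of a vector in any bimodule.

\begin{lemma}\label{lem:average}
Suppose $x\in Z$ and $(x,Z\cap\partial x)$ is erasable.
Let $n$ be a vector in an $A$--$A$ bimodule which commutes with $A(Z\setminus x)$.
Then
\[
n=\sum_mn_mk_m^*,\qquad\text{where}\qquad n_m:=\sum_ib_i\,n\,k_mb_i^*\quad\text{commutes with }A(Z).
\]
\end{lemma}

\begin{proof}
The vector $nk_m$ commutes with $A(Z\setminus x)$.
So for $c\in A(Z)$,
\[
cn_m=\sum_{i,j}b_j\Phi(b_j^*cb_i)\,nk_m\,b_i^*=\sum_{i,j}b_j\,nk_m\,\Phi(b_j^*cb_i)b_i^*=n_mc.
\]
Also $\sum_mn_mk_m^*=\sum_ib_in\Phi(b_i^*)=\sum_ib_i\Phi(b_i^*)n=n$.
\end{proof}

\subsection{DHR bimodules}

A \emph{DHR bimodule} is an $A$--$A$ bimodule $N$ with a positive definite right $A$-valued inner product, on which the left action is a $*$-representation, and which is generated as a right module by finitely many vectors commuting with $A(B^c)$ for some ball $B$.
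This is the definition of \cite{Jon24} before norm completion, except that transportability will be automatic.
Write $N(y)$ for the space of vectors commuting with $A(y^c)$.

By Lemma~\ref{lem:squares}(2) with $S=\partial x$, the expectations $E_{B\setminus x}$ for large balls $B$ around $x$ define a conditional expectation $E\colon A\to A(x^c)$, which has a basis $b_i\in A(x^+)$.
Give
\[
M_x:=A\otimes_{A(x^c)}A\qquad\text{the inner product}\qquad\langle a\otimes c|a'\otimes c'\rangle:=c^*E(a^*a')c'.
\]
It is a DHR bimodule, generated by the vectors $b_i\otimes1$.

\begin{proposition}\label{prop:DHR}
$\DHR(A)$ is a unitary symmetric fusion category, and every simple object is a summand of $M_x$.
\end{proposition}

\begin{proof}
Fix a site $y$, and let $n\in N$ commute with $A(B^c)$ for a ball $B$ centered at $y$.
Remove the sites of $B\setminus y$ in the order opposite to \ref{G:spiral}.
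Each site meets the complement of the current disk in an arc, so Lemmas~\ref{lem:erase} and~\ref{lem:average} give $n\in N(y)A$.
Thus $N$ has finitely many generators in $N(y)$.
Their inner products commute with $A(y^c)$, so their Gram matrix has entries in $A(y)$.
Multiplying by its inverse square root, taken on its support, we get a \emph{basis} $n_i\in N(y)$, meaning that $n=\sum n_i\langle n_i|n\rangle$ for all $n$.

It follows that $N(y)$ is finite dimensional, and hence so are all spaces of bimodule maps.
Bases also show that $\DHR(A)$ is a $\rm C^*$-category closed under summands and $\otimes_A$.
Its unit is simple, as $A$ has trivial center.

Each $n\in N(x)$ gives a map $M_x\to N$ by $a\otimes c\mapsto anc$.
So $N$ is a summand of a multiple of $M_x$, and there are finitely many simple objects.
The bimodule $M_x$ is self-dual, with evaluation $a\otimes c\otimes c'\mapsto aE(c)c'$ and coevaluation $1\mapsto\sum b_i\otimes1\otimes b_i^*$ on $M_x\otimes_AM_x=A\otimes_{A(x^c)}A\otimes_{A(x^c)}A$.
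So all objects have duals.

Following \cite{Jon24}, for $x\ne y$ define $u\colon N\otimes_AN'\to N'\otimes_AN$ by
\[
u(n\otimes n'a):=n'\otimes na\qquad(n\in N(x),\ n'\in N'(y),\ a\in A).
\]
Both inner products are $\langle n_1|n_2\rangle\langle n_1'|n_2'\rangle$ on such tensors with $a=1$, so $u$ is a well-defined unitary.
If $x'\neq y$ is adjacent to $x$, then \ref{R1} gives $N(x')\subseteq N(x)A(x\cup x')$, so $u$ does not change when $x$ is replaced by $x'$.
The same holds for $y$, so $u$ does not depend on the ordered pair $(x,y)$.
Choosing $x,y$ outside a given clique shows that $u$ is left linear, and exchanging them shows that $u^2=\id$.
Naturality and the hexagon identities follow from the formula.
\end{proof}

By \cite{DR89}, a unitary symmetric fusion category is equivalent to $\Rep(G,z)$ for a finite group $G$ and a central $z$ with $z^2=1$.
This is the category of unitary representations of $G$, with the flip twisted by the sign rule for the grading defined by $z$.
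This proves the first part of Theorem~\ref{thm:A}.

\subsection{Construction of the field net}

We write $E_G$ for the average over a $G$-action.

\begin{lemma}\label{lem:fixed}
Let $G$ act on an abstract spin system $F$ preserving each $F(X)$, with fixed point net $F_0$.
Suppose $F(T)=F(s)F(T)^G$ for every clique $T$ and $s\in T$.
Then $F(X)=F(s)F_0(X)$ and $F(X)^G=F_0(X)$ for every connected $X$ and $s\in X$.
\end{lemma}

\begin{proof}
Applying the hypothesis to edges shows that $W:=F(s)F_0(X)$ does not depend on $s\in X$.
For a clique $T\subseteq X$, taking $s\in T$ gives $F(T)W\subseteq W$.
So $W$ is a left ideal of $F(X)$ containing $1$.
Now apply $E_G$.
\end{proof}

\begin{construction}
Suppose $A$ is bosonic with gauge group $G$.
The algebra $\Fun(G)$ is a commutative Q-system in $\Rep(G)$ which contains every irreducible representation, and contains the trivial one once.
Its image in $\DHR(A)$ is a $*$-algebra $F\supseteq A$ with $A'\cap F=\bbC$ \cite{DR90,CHJP}.
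Translation on the other side gives an action $\alpha$ of $G$ with $F^G=A$, and the inner product of $F$ is $E_G(f^*f')$.

Each $F(y)$ is a $*$-subalgebra, and commutativity of the Q-system says that $F(y)$ and $F(y')$ commute for $y\neq y'$.
Let $F(X)$ be generated by $A(X)$ and the $F(y)$ with $y\in X$.
Choose a basis $m_i\in F(s)$, where $s$ lies in a disk $D$.
If $f\in F$ commutes with $A(D^c)$, then so does $E_G(m_i^*f)$.
Hence
\begin{equation}\label{eq:relative}
F\cap A(D^c)'=F(s)A(D)=F(D).
\end{equation}
So $F$ is an abstract spin system, Lemma~\ref{lem:fixed} applies, and the fixed point net is $A$.
We call $F$ the \emph{field net}.
\end{construction}

\begin{proposition}\label{prop:complete}
The field net $F$ is complete.
\end{proposition}

\begin{proof}
\emph{Step 1: the trace.}
The functional $\tau'(f):=\sum_i\tau(E_G(m_i^*fm_i))$ is the trace of left multiplication on the projective right $A$-module $F$.
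So it is tracial and independent of the basis, and hence $G$-invariant.
Given $a\in A$, take the basis in $F(y)$ for a distant $y$.
Lemma~\ref{lem:squares}(3) gives $\tau'(a)=\tau(a)\tau'(1)$.
Thus $\tau\circ E_G$ is a faithful trace on $F$.

\emph{Step 2: $F$ is rational.}
Axiom \ref{R1} follows from \eqref{eq:relative} and $A'\cap F=\bbC$.
Let $x$ attach to $D$ along $S$, and pick $s\in S$.
Then $F(D\cup x)=F(s)A(S\cup x)A(D)\subseteq F(S\cup x)F(D)$.
Since $E_G(F(D))=A(D)$, the expectation onto $F(D)$ restricts to $E_D$ on $A$.
So it maps $F(S\cup x)=F(s)A(S\cup x)$ onto $F(S)$.

\emph{Step 3: $(x,\partial x)$ is erasable in $F$.}
Every simple object is a summand of $F$, so $M_x$ embeds isometrically in some $F^{\oplus n}$.
The image of $1\otimes1$ is a tuple $(k_m^*)$ in $F(x)$, and $E(a)=\sum E_G(k_mak_m^*)$ for $a\in A$.
Replace the $k_m$ by all the $|G|^{-1/2}\alpha_h(k_m)$.
Then $\Phi(f):=\sum k_mfk_m^*$ is equivariant and equals $E$ on $A$.
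For $s\in\partial x$, it maps $F(x^+)=F(s)A(x^+)$ onto $F(s)A(\partial x)=F(\partial x)$.
It is faithful because $E_G\Phi=EE_G$.

\emph{Step 4: double commutants.}
By Lemma~\ref{lem:erase} and \ref{G:spiral}, we can erase all sites of a ball, one at a time.
This sends any nonzero positive element of its algebra to a positive scalar, so $F$ is simple.
Consequently $Q''=Q$ for every finite dimensional unital $*$-subalgebra $Q\subset F$.
Indeed, each minimal central projection $p$ of $Q$ lies in $Q'$, and $pFp=pQ\otimes eFe$ for a minimal projection $e\leq p$ of $Q$.
Here $pQ'=1\otimes eFe$, and $eFe$ has trivial center because $e$ is full.

\emph{Step 5: Haag duality.}
Suppose the sites of a finite set $X$ can be erased from $\Lambda$ in some order.
All the $k_m$ involved lie in $F(X)$, so each element of $F(X)'$ is fixed at every stage and lies in $F(X^c)$.
Thus $F(X)'=F(X^c)$, and $F(X^c)'=F(X)$ by Step~4.

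First let $X$ be a proper subset of some $\partial x$, and erase its arcs one after another, moving along each arc.
The first site of an arc still has all six neighbors, and is covered by Step~3.
Each later site has five, and is covered by Lemma~\ref{lem:erase}.
So $X$ satisfies Haag duality.
By Lemma~\ref{lem:erase} and Step~3, every pair is now erasable, and the previous paragraph applies to every finite $X$.
\end{proof}

\subsection{Uniqueness of the field net}

\begin{lemma}\label{lem:recognize}
Write $\DHR(A)\cong\Rep(\widetilde G,z)$.
Let $P\supseteq A$ be a $*$-algebra with a faithful action of a finite group $G$, such that $P^G=A$ and $A'\cap P=\bbC$.
Suppose the inner product $E_G(p^*p')$ makes $P$ a DHR bimodule, and that $P(y)$ commutes with $P(y')$ for some $y\neq y'$.
Then $P$ corresponds to $\Fun(\widetilde G/H)$ for a normal subgroup $H\ni z$, and $G\cong\widetilde G/H$.
\end{lemma}

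\begin{proof}
Up to normalization, $P$ is a commutative Q-system.
It corresponds to a finite dimensional $\rm C^*$-algebra with a $\widetilde G$-action which is commutative in the graded sense and has only scalar invariants.
An odd element satisfies $a^*a=-aa^*$, so it vanishes.
The algebra is therefore $\Fun(\widetilde G/H)$ for a subgroup $H\ni z$.
The group $G$ acts faithfully on $\widetilde G/H$, commuting with $\widetilde G$, and it acts transitively because $P^G=A$.
So $H$ is normal and $G\cong\widetilde G/H$.
\end{proof}

\begin{proposition}\label{prop:converse}
Let $G$ act on a complete spin system $F$, preserving the trace and each $F(X)$.
Suppose each $F(s)$ contains projections $\delta_k$, $k\in G$, with $\sum\delta_k=1$ and $\alpha_h(\delta_k)=\delta_{hk}$.
Then the fixed point net is rational and bosonic, with gauge group $G$ and field net $F$.
In particular, for every complete $I$, the net $I\otimes\DW(G,\omega)$ is rational and bosonic with field net $I\otimes\cG$.
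\end{proposition}

\begin{proof}
Call the fixed point net $A$.
We have $f=|G|\sum_k\delta_kE_G(\delta_kf)$ for all $f$, so Lemma~\ref{lem:fixed} applies and $F$ is a DHR bimodule once $A$ is known to be rational.
Let $f\in F$ commute with $A(D^c)$, where $D$ is a disk or empty.
It also commutes with $F(t)$ for a distant $t$, hence with $F(D^c)=F(t)A(D^c)$, so $f\in F(D)$.
This gives \ref{R1} and $A'\cap F=\bbC$.
For \ref{R2}, the expectations of $F$ commute with $G$, and we apply $E_G$ to $F(D\cup x)=F(S\cup x)F(D)=F(S\cup x)A(D)$.

Now erase $x$ from $\Lambda$ in $F$, and replace the $k_m\in F(x)$ by their normalized orbits.
Then $\Phi$ restricts to a conditional expectation $A\to A(x^c)$ which is faithful on $A(x^+)$, and so has a basis.
The map $M_x\to F^{\oplus n}$ given by $a\otimes c\mapsto(ak_m^*c)_m$ pulls the inner product back to $c^*\Phi(a^*a')c'$, so it is injective.
By Proposition~\ref{prop:DHR}, $F$ contains every simple object.
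Hence the subgroup $H$ in Lemma~\ref{lem:recognize} is trivial.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $A_1,A_2$ be bosonic rational spin systems with gauge groups $G_j$ and field nets $F_j$.
Every isomorphism $\varphi\colon A_1^\st\to A_2^\st$ extends to an isomorphism $F_1^\st\to F_2^\st$ which is equivariant for some isomorphism $G_1\cong G_2$.
\end{proposition}

\begin{proof}
Identify $A_1$ with $\varphi(A_1)$, and let $P$ be the commutant of $\varphi(\cK)$ in $F_2^\st$.
The $\varphi(\cK_x)$ are commuting type I factors of bounded support, so expanding in their matrix units gives $F_2^\st\cong P\otimes\cK$.
The group $G_2$ acts faithfully on $P$ with fixed points $A_1$, and $A_1'\cap P=\bbC$.
Each $P\cap F_2^\st(X)$ has a finite dimensional algebra of fixed points, so it is finite dimensional.

Let $m_i\in F_2(y)$ be a basis over $A_2$.
Expanding $p=\sum m_iE_{G_2}(m_i^*p)$ in the same matrix units shows that $P=(P\cap F_2^\st(B))A_1$ for a ball $B$.
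So $P$ is a DHR bimodule of $A_1$.
By \eqref{eq:relative}, a vector of $P$ commuting with $A_1(y^c)$ is supported within a bounded distance of $y$, so such vectors at distant sites commute.

Lemma~\ref{lem:recognize} now shows that $G_2$ is a quotient of $G_1$.
By symmetry, $|G_1|=|G_2|$, so $H$ is trivial and $P\cong F_1$ equivariantly over $A_1$.
By \eqref{eq:relative} on both sides, the resulting isomorphism $F_1^\st\to F_2^\st$ and its inverse have bounded spread.
\end{proof}

\section{Invertibility of Complete Spin Systems}

In this section, $F$ is complete.
Erasing all sites of a finite set $X$ gives a faithful state on $F(X)$ of the form $f\mapsto\sum k_jfk_j^*$ with $k_j\in F(X^{+1})$.
So $F$ is simple, and $F(X)$ and $F(Z)$ generate their tensor product whenever $Z$ is disjoint from $X^{+1}$.

Our next step is to turn erasure into a homomorphism.

\begin{construction}\label{con:gamma}
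For each pair $(x,S)$, fix $\Phi$ and a basis $\{b_i\}$.
By Fact~\ref{fact:full}, fix a column $w$ over $F(S)\otimes\cK_x$ with $w^*w=1$ and $ww^*=(\Phi(b_i^*b_j))\otimes1$.
For $Z\ni x$ with $Z\cap\partial x=S$, define
\[
\gamma_x\colon F(Z)\otimes\cK\to F(Z\setminus x)\otimes\cK,\qquad\gamma_x(a):=\sum_{i,j}w_i^*\,(\Phi\otimes\id)(b_i^*ab_j)\,w_j.
\]
This is a unital $*$-homomorphism, since $a\mapsto(\Phi(b_i^*ab_j))$ is a homomorphism onto a subalgebra with unit $ww^*$.
It fixes elements supported outside $x^+$, and it enlarges any other support by at most $x^+$.

Color $\Lambda$ with seven colors so that the sets $x^+$ of one color are disjoint, and enumerate each color class.
For $Y\subseteq\Lambda$, compose the $\gamma_x$ for $x\in Y$, one color at a time.
Only finitely many of them affect a given element.
We obtain a homomorphism
\[
\gamma_Y\colon F^\st\to F(Y^c)\otimes\cK
\]
of spread at most $14$, with the following properties.
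\begin{itemize}
\item It fixes $F^\st(\Lambda\setminus Y^{+1})$.
\item Its restriction to $F^\st(X)$ depends only on $Y\cap X^{+15}$.
\item If $X\supseteq Y^{+1}$ is finite, it maps $F^\st(X)$ to itself and sends finite rank operators to finite rank operators.
\end{itemize}
\end{construction}

\begin{lemma}\label{lem:factor}
Let $\theta\colon F^\st\to\cK$ be a homomorphism of spread at most $r$, and let $\fB(X):=\theta(F^\st)'\cap\cK(X)$.
Then multiplication is an isomorphism $F^\st\otimes\fB\cong\cK$, and
\[
\cK(X)\subseteq\theta\big(F^\st(X^{+c})\big)\vee\fB(X^{+c})\qquad\text{with }c=4r+1.
\]
In particular, this applies with $F=\bbC$ to endomorphisms of $\cK$.
\end{lemma}

\begin{proof}
Regard $\cK$ as an $F$-bimodule through $\theta$.
An element $y\in\cK(X)$ commutes with $\theta(F(\Lambda\setminus X^{+r}))$.
Apply Lemma~\ref{lem:average} once for each site of $X^{+r}$.
We get a finite sum $y=\sum y_j\theta(f_j)$, where $f_j\in F(X^{+r+1})$, and $y_j\in\cK(X^{+2r+1})$ commutes with $\theta(F)$.
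Now expand $y_j$ in matrix units of the type I factor $\theta(\cK(X^{+3r+1}))$.
The coefficients commute with $\theta(F)$ and with all of $\theta(\cK)$, so they lie in $\fB(X^{+c})$.
This proves the inclusion.

Multiplication is normal on local algebras, because $F^\st(X)$ is a finite sum of type I factors.
It is injective because $F$ is simple: if $b\in\fB$ and $\theta(p)b=0$ for a nonzero projection $p\in F$, then $b=0$.
\end{proof}

\begin{theorem}\label{thm:invertible}
Every complete spin system is invertible.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:factor} to $\gamma_\Lambda\colon F^\st\to\cK$.
\end{proof}

Together with Propositions~\ref{prop:DHR} and~\ref{prop:complete}, this proves Theorem~\ref{thm:A}.
We also record a standard fact about support algebras.

\begin{lemma}\label{lem:slices}
Let $\fE$ be the commutant of a family of subalgebras of $\cK$, each supported in a set of diameter at most $r$.
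Suppose $\fE\subseteq\cK(\bigcup_vC_v)$ for finite sets $C_v$ at mutual distance greater than $r$.
Then each element of $\fE$ lies in the tensor product of finitely many of the algebras $\fE_v:=\fE\cap\cK(C_v)$.
\end{lemma}

\begin{proof}
Let $y\in\fE$, and apply a normal functional to all tensor factors other than $\cK(C_v)$.
Each algebra in the family either misses $C_v$ or meets no other $C_{v'}$.
In both cases it commutes with the resulting slice, which therefore lies in $\fE_v$.
The claim follows from the slice map theorem for von Neumann algebras.
\end{proof}

\section{The Anomaly of the Gauge Group}

We use the honeycomb of Voronoi cells of $\ell\Lambda$ for large $\ell$.
Its \emph{faces} $f$ partition $\Lambda$, with ties broken arbitrarily, and its \emph{edges} $e$ and \emph{vertices} $v$ form the \emph{skeleton}.
We fix a triangle at the center of each face, and write $g_f$ for its spin in the configuration $g$.

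\subsection{Frames}

\begin{definition}
Let $\beta$ be an action of $G$ on a net isomorphic to $\cK$, which we identify with $\cK$.
A \emph{frame} of range $R$ is a family $(\theta_g)_{g\in G^\cV}$ of automorphisms of spread at most $R$ such that:
\begin{itemize}
\item (locality) $\theta_g|_{\cK_x}$ depends only on the spins within distance $R$ of $x$, and
\item (equivariance) $\theta_{hg}=\beta_h\theta_g$ for all $h\in G$.
\end{itemize}
\end{definition}

The inverse of an automorphism of $\cK$ of spread at most $R$ again has spread at most $R$.
Replacing $\theta_g$ by $\theta_g\theta_{\mathbf1}^{-1}$, we always normalize frames so that $\theta_{\mathbf1}=\id$.

\begin{lemma}\label{lem:W}
Given a frame, there is an automorphism $W$ of $\cK\otimes\cG$ which fixes the diagonal operators of $\cG$ and satisfies $W(a\otimes1)=\sum_g\theta_g(a)\otimes|g\rangle\langle g|$.
For some $d\in Z^1(G,\cP)$,
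\[
W^{-1}(\beta_h\otimes L_h)W=\id\otimes\,d_hL_h.
\]
The class $[d]\in H^4(G,U(1))$ depends only on the frame.
Two frames which agree on $\cK_x$ for all $x$ in an upper or lower half-plane have the same class.
\end{lemma}

\begin{proof}
If $g'$ and $g$ differ in one spin, then $\theta_{g'}\theta_g^{-1}$ is the identity outside a ball of bounded radius around it.
So it is implemented by a unitary in that ball, which we may choose to depend only on nearby spins.
Color the spins with finitely many colors so that spins of one color are far apart.
Passing from $\mathbf1$ to $g$ one color at a time writes $\theta_g$ as a finite depth circuit whose gates $u_\Delta(g)$ are local functions of $g$.
Let $W$ be the circuit with controlled gates $\sum_gu_\Delta(g)\otimes|g\rangle\langle g|$.

By equivariance, $\beta_h\otimes L_h$ fixes $W(\cK\otimes1)$ pointwise.
So $W^{-1}(\beta_h\otimes L_h)W$ is the identity on $\cK$, preserves the commutant $\cG$, and agrees with $L_h$ on diagonal operators.
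Hence it has the stated form.
Any two choices of $W$ differ by an element of $\cP$, which changes $d$ by a coboundary.
If two frames agree on a half-plane, we may use the same gates on a smaller half-plane, and Proposition~\ref{prop:phases}(2) applies.
\end{proof}

\begin{proposition}\label{prop:independent}
Any two frames for $\beta$ have the same class.
\end{proposition}

\begin{proof}
Let $\theta,\theta'$ be frames of range $R\geq2$.
We first add a further copy of $\cK$ on which $\beta,\theta,\theta'$ act trivially, which changes neither class.
Take $\ell\gg R$, and let $p\colon\cV\to\cV$ send each triangle to the central triangle of its face.
Substituting $g\circ p$ for $g$ in the gates above replaces $d$ by $p_*d$.
So by Proposition~\ref{prop:phases}(1), we may replace $\theta_g,\theta'_g$ by $\theta_{g\circ p},\theta'_{g\circ p}$.
Their spread is still at most $R$.
On sites of $f$ farther than $2R$ from the skeleton, both now equal $\beta_{g_f}$.

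Call an edge \emph{upper} or \emph{lower} according to the height of its midpoint, and call a vertex \emph{mixed} if it meets both kinds.
Let $U$ be the union of the balls $U_v$ of radius $100R$ around the mixed vertices.
For $x\notin U$, define $\theta''_g$ on $\cK_x$ to be $\theta_g$ if the nearest edge is upper, and $\theta'_g$ otherwise.
Within any ball of radius $2R$, this map agrees with one of the two frames wherever it is defined.
So the factors $\theta''_g(\cK_x)$ commute, and their commutant is supported in $\bigcup U_v^{+R}$.
By Lemma~\ref{lem:slices}, the commutant is generated by its parts $\fE_v(g)\subseteq\cK(U_v^{+R})$.

Expanding in matrix units gives
\[
\cK(U_v^{+R})\subseteq\theta''_g\big(\cK(U_v^{+2R}\setminus U_v)\big)\otimes\fE_v(g).
\]
So $\fE_v(g)$ is a factor.
Slicing with a normal state on the first tensor factor gives a normal conditional expectation from $\cK(U_v^{+R})$ onto $\fE_v(g)$, so it has type I.
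It is infinite dimensional, because it contains the added ancillas in $U_v$.

The factor $\fE_v(g)$ depends only on the three spins $g_f$ around $v$, and $\fE_v(hg)=\beta_h\fE_v(g)$.
Since $G$ acts freely on triples, we may choose an isomorphism $\cK(U_v)\to\fE_v(g)$ for one triple in each orbit, taking the identity for the trivial triple, and extend by equivariance.
This completes $\theta''$ to a frame.
It agrees with $\theta$ on an upper half-plane and with $\theta'$ on a lower one, so Lemma~\ref{lem:W} finishes the proof.
\end{proof}

When $\beta$ has a frame, we call this class its \emph{anomaly} $\omega(\beta)$.
Transporting a frame and its $W$ shows that the anomaly is invariant under conjugation by any isomorphism, and under adding a copy of $\cK$ with the trivial action.

\begin{lemma}\label{lem:model}
For $d\in Z^1(G,\cP)$, the action $\id\otimes\,dL$ on $\cK\otimes\cG$ has a frame, and its anomaly is $[d]$.
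\end{lemma}

\begin{proof}
Let $\cG_1$ be the given spins, and let $\cG_2$ be the spins indexing the frame.
By Proposition~\ref{prop:phases}(1), the cocycles $d\otimes1$ and $1\otimes d$ on $\cV\sqcup\cV$ are cohomologous.
So $dL\otimes L$ is conjugate to $L\otimes dL$ by a diagonal automorphism.
The substitution $(g_1,g_2)\mapsto(g_2^{-1}g_1,g_2)$ conjugates the latter to $\id\otimes\,dL$.
The composite $W$ fixes the diagonal operators of $\cG_2$, and hence preserves their commutant.
So on $\cK\otimes\cG_1$ it has the form $a\mapsto\sum\theta_g(a)\otimes|g\rangle\langle g|$ for a local family of automorphisms.
These elements are invariant, so $\theta$ is a frame, and its class is $[d]$.
\end{proof}

\subsection{Existence of frames}

The next proposition is where it matters most that our spin systems have finite dimensional local algebras.

\begin{proposition}\label{prop:frames}
Let $\alpha$ be an action of $G$ on a complete spin system $F$ which preserves each $F(X)$, and suppose $F^\st\otimes F'\cong\cK$.
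Then the action $\alpha\otimes\id$ on $F^\st\otimes F'\otimes\cK$ has a frame.
\end{proposition}

\begin{proof}
Identify $F^\st\otimes F'$ with a copy $\cS$ of $\cK$, write $\beta$ for the action on $\cS$, and write $\cK'$ for the last tensor factor.
Supports in $\cS$ and in $F^\st\otimes F'$ differ by a bounded amount.

\emph{Step 1: an equivariant family of endomorphisms.}
Let $Y$ be the set of sites with a neighbor in a different face.
The sets $f\setminus Y$ are pairwise nonadjacent, so $F(Y^c)$ is the tensor product of their algebras.
Thus $\alpha_g:=\bigotimes_f\alpha_{g_f}$ is an automorphism of $F(Y^c)\otimes\cK$ which preserves supports.
Put
\[
\eta_g:=(\alpha_g\gamma_Y)\otimes\id_{F'}.
\]
This endomorphism of $\cS$ depends locally on $g$, satisfies $\eta_{hg}=\beta_h\eta_g$, and has spread bounded independently of $\ell$ and $g$.
It equals $\beta_{g_f}$ on the part of $f$ away from the skeleton.
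So the commutant $\fB_g$ of its image is supported near the skeleton.
Since $\eta_g$ fixes $F'$, whose center is trivial, we have $\fB_g\subseteq F^\st$.

\emph{Step 2: $\fB_g\cap F^\st(X)$ is finite dimensional for each finite $X$.}
Choose finitely many faces which cover $X^{+50}$, and let $Y_0$ be the part of $Y$ inside them.
Let $\alpha^0_g$ be the automorphism of $F(Y_0^c)\otimes\cK$ which acts by $\alpha_{g_f}$ on these faces and trivially elsewhere, and set $\eta^0:=\alpha_g^0\gamma_{Y_0}$.
Then $\eta^0$ agrees with $\eta_g$ on $\cK_x$ for $x\in X^{+14}$.
For all other $x$, the support of $\eta^0(\cK_x)$ misses $X$.
So $\fB_g\cap F^\st(X)$ commutes with $\eta^0(\cK)$.

Take a finite $X_1\supseteq X\cup Y_0^{+1}$.
By Construction~\ref{con:gamma}, $\eta^0(\cK(X_1))$ is a unital type I subfactor of $F^\st(X_1)$ whose minimal projections have finite rank.
Its relative commutant in $F^\st(X_1)$ is therefore finite dimensional, and it contains $\fB_g\cap F^\st(X)$.

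\emph{Step 3: cutting the edges.}
By Lemma~\ref{lem:factor}, there is an $s$, independent of $\ell$ and $g$, such that
\begin{equation}\label{eq:generate}
\cS_x\subseteq\eta_g(\cS(x^{+s}))\vee\fb_x(g),\qquad\text{where}\qquad\fb_x(g):=\fB_g\cap F^\st(x^{+s}).
\end{equation}
The algebra $\fb_x(g)$ depends locally on $g$, and $\fb_x(hg)=\beta_h\fb_x(g)$.
Choose $r$, independent of $\ell$, which bounds the spreads of $\eta_g$ and $\beta_h$, the radius of the support of $\fb_x(g)$ around $x$, and the distance from the support of $\fB_g$ to the skeleton.
Take $\ell=1000r$.

Let $B_e$ be the ball of radius $20r$ at the midpoint of the edge $e$.
Let $\fD_e\subseteq\widetilde\fD_e$ be generated by the $\fb_x(g)$ for $x\in B_e$ and for $x\in B_e^{+r}$ respectively.
Both are finite dimensional by Step~2.
Choose a minimal projection $q_e\in\fD_e$.
By \eqref{eq:generate}, a central projection of $\widetilde\fD_e$ commutes with the factor $\cS(B_e^{+r})$, which contains $q_e$.
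So $q_e$ is full in $\widetilde\fD_e$.
Fix a site $x_e\in B_e$, and use Fact~\ref{fact:full} to choose an isometry $w_e\in\widetilde\fD_e\otimes\cK'_{x_e}$ with range projection $q_e\otimes1$.
These data need only depend on the two spins $g_f$ adjacent to $e$.
We choose them for one pair in each $G$-orbit, and extend by equivariance.

Let $\fE\subseteq\fB_g$ be the subalgebra commuting with all the $\fD_e$.
By \eqref{eq:generate}, it commutes with each $\cS(B_e)$.
So it is supported in the $r$-neighborhood of the skeleton with the balls $B_e$ removed, which consists of one piece $C_v$ around each vertex.
By Lemma~\ref{lem:slices}, $\fE$ is generated by the commuting finite dimensional algebras $\fE_v=\fE\cap\cS(C_v)$.

For a finite set $J$ of edges, write $w_J$ and $q_J$ for the products of the $w_e$ and $q_e$ over $J$.
Define a unital $*$-homomorphism
\[
j\colon\fE\otimes\cK'\to\fB_g\otimes\cK',\qquad j(y):=w_J^*yw_J\quad\text{for $J$ large}.
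\]
We claim that $j$ is surjective.
Given $y\in\fB_g\otimes\cK'$, choose $J$ so that $y$ commutes with $\widetilde\fD_e\otimes\cK'_{x_e}$ for all $e\notin J$.
The element $w_Jyw_J^*$ lies in the corner of $q_J$, which is a minimal projection of $\bigotimes_{e\in J}\fD_e$.
Let $(\epsilon_{ik})$ be matrix units for its block, with $\epsilon_{11}=q_J$, and put $y':=\sum_i\epsilon_{i1}w_Jyw_J^*\epsilon_{1i}$.
Then $y'$ commutes with every $\fD_e$, and $j(y')=y$.

\emph{Step 4: the frame.}
The algebras $\eta_g(\cS)$, $N_v:=j(\fE_v)$, and $j(\cK'_x)$ mutually commute.
By Lemma~\ref{lem:factor} and Step~3, they generate $\cS\otimes\cK'$.
So each $N_v$ has trivial center, and is a full matrix algebra.
It is supported within distance $\ell$ of $v$, depends only on the three spins $g_f$ around $v$, and satisfies $N_v(hg)=\beta_hN_v(g)$.

Fix a site $x_v$ at each vertex, and choose isomorphisms $\cK'_{x_v}\to N_v(g)\otimes\cK'_{x_v}$ equivariantly in the triple of spins.
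Define $\theta_g$ by these isomorphisms on the $\cK'_{x_v}$, by $j$ on all other $\cK'_x$, and by $\eta_g$ on $\cS$.
Each $\theta_g$ is an automorphism of $\cS\otimes\cK'$, and the family is local and equivariant.
\end{proof}

\section{Classification and Application to Braided Categorical Nets}

Let $A$ be a bosonic rational spin system with gauge group $G$ and field net $(F,\alpha)$.
By Theorem~\ref{thm:invertible}, there is a net $F'$ with $F^\st\otimes F'\cong\cK$.
We define $\omega(A)$ to be the anomaly of $\alpha\otimes\id$ on $F^\st\otimes F'\otimes\cK$, which exists by Proposition~\ref{prop:frames}.
It does not depend on $F'$.
Indeed, if $F''$ is another inverse, then reordering tensor factors gives
\[
(F^\st,\alpha)\otimes F'\otimes(F^\st\otimes F'')\cong(F^\st,\alpha)\otimes F''\otimes(F^\st\otimes F').
\]
Here and below, $G$ acts trivially on any factor whose action is not displayed.

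We need one more lemma, which says that the field net absorbs the auxiliary spins.

\begin{lemma}\label{lem:absorb}
There is an equivariant isomorphism $(F^\st,\alpha)\otimes(\cG,L)\cong(F^\st,\alpha)$.
\end{lemma}

\begin{proof}
Let $m_i\in F(x)$ be a basis for $E_G$, and put $c_h:=\sum m_i\alpha_h(m_i^*)$.
The basis identities give $fc_h=c_h\alpha_h(f)$ for all $f\in F$.
So $c_h\in A'\cap F=\bbC$, and $c_h=0$ for $h\neq1$.
As $\sum_hc_h=|G|$, we get $c_1=|G|$.

By Fact~\ref{fact:full}, choose $w_i\in A(x)\otimes\cK_x$ with $\sum w_i^*w_i=1$ and $w_iw_j^*=E_G(m_i^*m_j)$.
Set $s_h:=|G|^{-1/2}\sum_iw_i^*\alpha_h(m_i^*)\in F^\st(x)$.
Then
\[
s_h^*s_k=\delta_{h,k},\qquad\sum_hs_hs_h^*=1,\qquad\alpha_h(s_k)=s_{hk}.
\]
So $f\otimes|h\rangle\langle k|\mapsto s_hfs_k^*$ is an equivariant isomorphism which absorbs one spin at $x$ and fixes everything supported away from $x$.
Apply this twice at every site.
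\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose $d$ with $[d]=\omega(A)$ as in Proposition~\ref{prop:phases}(3).
By Lemmas~\ref{lem:absorb} and~\ref{lem:W}, there are equivariant isomorphisms
\begin{align*}
(F^\st,\alpha)
&\cong(F^\st,\alpha)\otimes(\cG,L)\otimes\cK\otimes\cK\\
&\cong\big[(F^\st,\alpha)\otimes F'\otimes\cK\otimes(\cG,L)\big]\otimes F^\st\\
&\cong\big[\cK\otimes(\cG,dL)\big]\otimes F^\st.
\end{align*}
We now take fixed points.
Fixed point nets are generated by cliques, and by Lemma~\ref{lem:fixed} they contain all invariant operators on connected sets.
So an equivariant isomorphism restricts to an isomorphism of fixed point nets.
This gives $A^\st\cong(F\otimes\DW(G,\omega(A)))^\st$.
In particular, two spin systems with the same invariants are stably isomorphic.

Conversely, suppose $A_1^\st\cong A_2^\st$.
Proposition~\ref{prop:unique} gives an isomorphism $F_1^\st\cong F_2^\st$ which is equivariant for some $G_1\cong G_2$.
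We may use the same inverse $F'$ for both field nets.
The two actions are then conjugate, so they have the same anomaly.

Finally, let $I$ be complete and let $\omega\in H^4(G,U(1))$.
By Proposition~\ref{prop:converse}, $I\otimes\DW(G,\omega)$ is rational and bosonic with gauge group $G$.
Its field net $I\otimes\cG$ is stably isomorphic to $I$, and its class is $\omega$ by Lemma~\ref{lem:model}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Proposition~\ref{prop:braided}, $A_\cB$ is rational.
By \cite[Thm.~E]{JNP}, the DHR category of its norm completion is braided equivalent to the M\"uger center of $\cB$.
Completion identifies our DHR category with that one: a localized basis has local matrix coefficients by algebraic Haag duality, so it spans a DHR bimodule in our sense.
Thus $A_\cB$ is bosonic with gauge group $G$, and Theorem~\ref{thm:B} applies.
If $\cB$ is modular, then $G$ is trivial, so $A_\cB$ is its own field net and is invertible by Theorem~\ref{thm:A}.
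\end{proof}

It is natural to expect that $\omega_\cB$ is the obstruction to a minimal nondegenerate extension of $\cB$.
We do not prove this.

\appendix

\section{Cohomology of Local Phases}\label{app:phases}

Here we prove Proposition~\ref{prop:phases}, by the usual descent argument.
Let $K$ be a rescaled copy of the triangulation of the plane with vertex set $\Lambda$.
A cover $\cU=(U_a)$ of the spins, indexed by the vertices of $K$, is \emph{admissible} if $U_a$ lies within a bounded distance of $a$, and $U_\sigma:=\bigcap_{a\in\sigma}U_a$ is nonempty exactly when $\sigma$ spans a simplex.
One example takes $U_x$ to be the six triangles around $x\in\Lambda$.
Arbitrarily coarse examples are given by the $\ell/10$-neighborhoods of the faces of the honeycomb.

Define the $G$-modules
\[
C_k:=\prod_{\dim\sigma=k}\Fun(G^{U_\sigma},U(1)),
\]
with the simplicial boundary maps.
Send $(\phi_a)\in C_0$ to the element $c(g',g)=\prod_a\phi_a(g')/\phi_a(g)$ of $\cP$, and let $\cP_\cU$ be the image.
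We claim that
\begin{equation}\label{eq:resolution}
1\to U(1)\to C_2\to C_1\to C_0\to\cP_\cU\to1
\end{equation}
is exact, where $U(1)$ maps to multiples of the fundamental cycle.

For a finite set $Y$ of spins, let $N_Y$ be the group of $U(1)$-valued functions on $G^Y$ which equal $1$ whenever some spin in $Y$ is the identity.
By inclusion--exclusion, $\Fun(G^U,U(1))=\prod_{Y\subseteq U}N_Y$.
This splits the complex $C_\bullet$, as a complex of groups, into a product over $Y$.
For $Y\neq\emptyset$, the $\sigma$ with $Y\subseteq U_\sigma$ are the faces of one simplex, if there are any.
That component has homology $N_Y$ in degree $0$ only.
For $Y=\emptyset$, we get the locally finite chain complex of the plane, whose homology is $U(1)$ in degree $2$ only.
Likewise, an element $c\in\cP$ is determined by the function $g\mapsto c(g,\mathbf1)$ on finitely supported configurations, which factors uniquely as $\prod_{Y\ne\emptyset}\phi_Y$ with $\phi_Y\in N_Y$.
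This proves exactness.
Locality of $c$ means that $\phi_Y=1$ whenever $Y$ has large diameter, so $c\in\cP_\cU$ for all sufficiently coarse $\cU$.

Since $G$ acts freely on each $G^{U_\sigma}$, the modules $C_k$ are coinduced and have no higher cohomology.
Dimension shifting along \eqref{eq:resolution} gives
\[
H^1(G,\cP_\cU)\cong H^4(G,U(1)).
\]

Now let $p$ be a map of sets of spins with bounded displacement, and let $\cU$ be admissible for its source.
If $\cU'$ is a sufficiently coarse admissible cover of its target, we can choose $\lambda$ with $p(U_a)\subseteq U'_{\lambda(a)}$.
The map $\lambda$ is simplicial and has bounded displacement, so it preserves the fundamental class.
Together with $p_*$, it induces a map between the two sequences \eqref{eq:resolution} which is the identity on $U(1)$.
Taking $p=\id$ shows that our isomorphisms are compatible with coarsening.
As $G$ is finite, they define an isomorphism $H^1(G,\cP)\cong H^4(G,U(1))$.
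General $p$ gives (1), and the cover by the six triangles around each site gives (3).

For (2), suppose $d$ and $d'$ agree on an upper half-plane; the other case is the same.
The factors $\phi_Y$ of $d_h/d'_h$ are then trivial whenever $Y$ meets that half-plane.
Choose a coarse $\cU$, and a subcomplex $K^-\subset K$ which is a sufficiently large closed lower half-plane.
Then $d/d'$ takes values in the image $\cP^-$ of the $0$-chains on $K^-$.
Repeat the argument above with $K^-$ in place of $K$.
A closed half-plane has no locally finite homology, so we obtain an exact sequence
\[
1\to C_2^-\to C_1^-\to C_0^-\to\cP^-\to1
\]
with coinduced $C_k^-$.
Hence $H^1(G,\cP^-)$ is trivial, and $[d]=[d']$.
\qed

\end{document}
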